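\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\point}{\vspace{2mm}\par\noindent\refstepcounter{subsection}{\thesubsection.} }
\newcommand{\tpoint}[1]{\vspace{2mm}\par\noindent\refstepcounter{subsection}{\thesubsection.} {\bf #1. ---} }
\newcommand{\epoint}[1]{\vspace{2mm}\par\noindent\refstepcounter{subsection}{\thesubsection.} {\em #1.} }
\newcommand{\bpoint}[1]{\vspace{2mm}\par\noindent\refstepcounter{subsection}{\thesubsection.} {\bf #1.} }

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\pagestyle{plain}
\title{Murphy's Law for $\mu$-constant strata}
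\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to smooth factors, which germs are $\mu$-constant strata of isolated hypersurface singularities in $n\geq 3$ variables: they are all the germs of reduced schemes defined over $\Qbar$. This follows from a global statement. Every connected affine variety over $\Qbar$ is the image of an entire $\mu$-homotopy class of surface singularities, under a smooth morphism with rational fibers.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\point\label{d:stratum}Let $\OO=\C\{x_1,\dots,x_n\}$, with maximal ideal $\mm$. Let $f\in\mm^2$ have finite Milnor number $\mu=\dim\OO/\Jac(f)$, where $\Jac(f)$ is the ideal of partial derivatives. A basis $\varphi_1,\dots,\varphi_\mu$ of $\OO/\Jac(f)$ gives a semiuniversal unfolding $F_t=f+\sum t_i\varphi_i$. The {\em $\mu$-constant stratum} $S(f)\subset(\C^\mu,0)$ is the set of $t$ for which $F_t$ has, near the origin, a critical point with Milnor number $\mu$ and critical value $0$. It is an analytic germ, and its dimension is the modality of $f$ \cite{gabrielov}. It carries the reduced structure, as do all complex spaces in this paper. Varieties may be reducible.

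The stratum is smooth when $n\leq 2$ \cite{wahl}. Whether it is always smooth was a well-known question (see \cite{arnold}), until Luengo gave a counterexample with $n=3$ \cite{luengo}. We address the problem this leaves: which germs occur?

\epoint{Definition}\label{d:class} Let $J=\mm^2/\mm^{\mu+2}$, viewed as a space of polynomials, and let $\Sigma_\mu\subset J$ be the locus where the Milnor number at the origin is $\mu$. It is cut out by the rank condition $\dim\OO/(\Jac(g)+\mm^{\mu+1})=\mu$, so it is a locally closed subvariety defined over $\Q$. A {\em $\mu$-homotopy class} is a connected component of $\Sigma_\mu$. Nothing is lost by passing to jets, since a germ of Milnor number $\mu$ is $(\mu+1)$-determined \cite[\S I.2.2]{gls}.

Fix an embedding $\Qbar\subset\C$. We prove two theorems, one global and one local.

\tpoint{Universality Theorem for $\mu$-homotopy classes}\label{t:global}{\em Let $Y$ be a connected complex affine variety defined over $\Qbar$. There is a $\mu$-homotopy class in three variables that is isomorphic to a Zariski open subset of $Y\times W$ surjecting onto $Y$, where $W$ is a smooth irreducible rational variety. The projection to $Y$ is invariant under changes of coordinates in $(\C^3,0)$.}

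\tpoint{Murphy's Law for $\mu$-constant strata}\label{t:local}{\em Let $n\geq 3$, let $Y$ be a complex variety defined over $\Qbar$, and let $y\in Y(\C)$. Then there is an isolated singularity $f$ in $n$ variables with
\[
S(f)\cong (Y,y)\times(\C^k,0)
\]
for some $k$. Conversely, the product of any $\mu$-constant stratum with a suitable smooth germ is a germ of a variety defined over $\Q$.}

\vspace{2mm}
Thus a $\mu$-constant stratum need not be normal or Cohen--Macaulay, and it can have any number of components, with arbitrary differences between their dimensions. By Theorem~\ref{t:global}, every irreducible variety over $\Qbar$ is stably birational to a $\mu$-homotopy class. In particular, there are irreducible classes that are not unirational.

\epoint{Main points of the argument} Our singularities are superisolated, and their tangent cones are line arrangements whose incidences encode the equations of $Y$. Two points need care if we are to obtain all of $Y$ and all of a $\mu$-homotopy class.

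First, one combinatorial type must serve for every point of $Y$, and it must record every concurrence, since an accidental triple point changes $\mu$. We achieve this by rewriting the equations so that no two quantities are forced to agree, and by using complete quadrangles all six of whose slopes are already marked.

Second, we must show that a $\mu$-constant family can neither smooth the arrangement nor let it degenerate. The delicate case is a limit in which two lines collide, where the usual formula for the Milnor number no longer applies. We exclude it using a Lefschetz number of the monodromy.

\epoint{Earlier work} Luengo \cite{luengo} introduced superisolated singularities, and with them the idea of transferring pathologies from equisingular families of plane curves to $\mu$-constant strata. Stevens \cite{stevens} studied this phenomenon by means of the $V$-filtration. See \cite{alm} for the singular and reducible strata obtained in this way, and \cite{eo} for the use of Zariski pairs to separate components of $\mu^*$-constant strata.

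Universality for configurations is due to Mn\"ev \cite{mnev} and Sturmfels \cite{sturmfels}, and rests on von Staudt's constructions. Scheme-theoretic versions were given by Lafforgue \cite[Thm.~I.14]{lafforgue} and by Lee and Vakil \cite{lv}. We take from them the device of separating values by adding free variables. Vakil \cite{vakil} proved Murphy's Law for many moduli spaces, including equisingular families of plane curves.

The deepest result we use is the equimultiplicity theorem of Fern\'andez de Bobadilla and Pe{\l}ka \cite{fp}. Given that theorem, the local step in \S\ref{s:open} follows Luengo's method. Hertling \cite{hertling} has put a possibly nonreduced complex structure on $S(f)$, and we make no claim about its nilpotents.

\section{Outline of the construction}

\bpoint{Strategy}\label{s:strategy} Let $Y$ be as in Theorem~\ref{t:global}. Choose a model of $Y$ over a number field, and regard it as an affine scheme over $\Q$. Its complex points form a variety
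\[
Y'=\{f_1=\dots=f_e=0\}\subset\A^\nu,\qquad 0\neq f_j\in\Z[y_1,\dots,y_\nu],\quad \nu\geq 1.
\]
This is a disjoint union of conjugates of $Y$, and has $Y$ as a connected component. We will construct an open and closed subset $\Omega\subset\Sigma_\mu$ that is isomorphic to an open subset of $Y'\times W$ surjecting onto $Y'$. The part lying over $Y$ will be the required class.

\bpoint{Notation for arrangements and germs} The {\em type} of a finite set of distinct labeled points of $\proj^2$ is the list of its collinear triples. Dually, the type of a labeled line arrangement is the list of its concurrent triples. An {\em automorphism} of a type is a permutation of the labels preserving this list.

For a plane curve $C$, let $\beta(C)$ be the topological Euler characteristic of $\proj^2\setminus C$. If $C$ is reduced of degree $d$, let $\mu(C)$ be the sum of the Milnor numbers of its singular points. Then
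\begin{equation}\label{e:beta}
\beta(C)=d^2-3d+3-\mu(C),
\end{equation}
and $\mu(C)$ is upper semicontinuous among reduced curves of degree $d$.

Write a germ in three variables of multiplicity $d\geq2$ as a sum of forms $g=g_d+g_{d+1}+\cdots$, and put $C_g=\{g_d=0\}\subset\proj^2$. The germ is {\em superisolated} if $g_d$ is squarefree and $g_{d+1}$ vanishes at no singular point of $C_g$.

\bpoint{Results we quote}\label{s:quoted}
\begin{enumerate}
\item[(a)] In a continuous family of power series with constant finite Milnor number, the multiplicity is constant \cite[Thm.~1.1]{fp}. Hence the multiplicity is locally constant on $\Sigma_\mu$.
\item[(b)] The spectrum, and hence the characteristic polynomial of the monodromy $T$, is locally constant on $\Sigma_\mu$ \cite{varchenko}.
\item[(c)] Take an embedded resolution of an isolated hypersurface singularity. Let $E_m^\circ$ be the set of points over the origin at which the total transform has a local equation $z^m$. Then the Lefschetz number of $T^k$ is $\sum_{m\mid k}m\,\chi(E_m^\circ)$ \cite{acampo}.
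\item[(d)] If all critical points of a small perturbation of an isolated singularity have the same critical value, then there is only one critical point \cite{gabrielov,lazzeri,le}.
\end{enumerate}

\bpoint{Reduction to three problems}\label{s:three}

{\em Encoding problem.} Find a type $\TT$ of line arrangements, with four distinguished lines in general position, that has the following properties. Here $R$ is the variety of labeled realizations of $\TT$ in which the four distinguished lines are in a fixed position.
\begin{enumerate}
\item[(i)] $R$ is isomorphic to an open subset of some $Y'\times\A^N$ surjecting onto $Y'$.
\item[(ii)] $\TT$ has no automorphism other than the identity.
\item[(iii)] Every line meets the union of the others in at least three points, and some line meets it in at least four.
\end{enumerate}

Given such a type, with $d$ lines, let $C$ be a realization and put $\mu=(d-1)^3+\mu(C)$. Let $\Omega\subset J$ be the set of superisolated $g$ for which $C_g$ is a line arrangement admitting a labeling of type $\TT$.

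{\em Openness problem.} Show that $\Omega$ is an open subset of $\Sigma_\mu$.

{\em Closedness problem.} Show that $\Omega$ is closed in $\Sigma_\mu$.

The last two problems refer to the classical topology. Together they make $\Omega$ a union of connected components of $\Sigma_\mu$. We solve the first problem in \S\ref{s:arr}. In \S\ref{s:assemble} we solve the other two and deduce the theorems.

\section{The arrangements}\label{s:arr}

In this section we work in the dual plane, with configurations of points.

\bpoint{Equations with distinct values}\label{s:equations} We first replace the equations of $Y'$ by a finite set $\Phi$ of symbols, including the constants $0$ and $1$, subject to relations of the forms $a+b=c$ and $ab=c$.

Substitute $y_i=z_{3i-2}+z_{3i-1}+z_{3i}$ in the $f_j$, and expand. Choose a finite set of monomials in the $z_i$ that is closed under taking divisors and contains all the $z_i$, the monomial $z_1^2$, and all monomials appearing in the expansions. Put these monomials in $\Phi$, along with $0$. For each of them of degree at least two, say $m$, impose one relation $z_i\cdot m'=m$.

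Now write one of the expansions as $\sum_{k=1}^r\epsilon_km_k$, where $\epsilon_k=\pm1$ and the monomials $m_k$ may repeat. Add new symbols
\[
u_1,\dots,u_r,\qquad v_1,\dots,v_r,\qquad s_0,\dots,s_{2r-1},
\]
and let $s_{2r}$ mean $s_0$. For $1\leq k\leq r$, impose $u_k+m_k=v_k$ if $\epsilon_k=1$, and $v_k+m_k=u_k$ if $\epsilon_k=-1$. Impose also
\[
s_{k-1}+v_k=s_k,\qquad s_{r+k}+u_k=s_{r+k-1}.
\]
Do this for each $f_j$, using new symbols each time.

The relations express every symbol as a polynomial in the $z_i$ and the various $u_k$ and $s_0$. The only conditions left over are those of the form $s_{2r}=s_0$, which say that $f_j(y)=0$. So the variety of solutions is $Y'\times\A^{N_0}$. The coordinates on the second factor are the $z_{3i-2}$, the $z_{3i-1}$, and the various $u_k$ and $s_0$. Let $Z\subset Y'\times\A^{N_0}$ be the open set on which the symbols take pairwise distinct values.

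\tpoint{Lemma}\label{l:distinct}{\em The projection $Z\to Y'$ is surjective.}

\begin{proof}
Fix $y\in Y'$. We must show that the symbols restrict to distinct polynomials on $\{y\}\times\A^{N_0}$. There $z_{3i}=y_i-z_{3i-2}-z_{3i-1}$, so $z_1,\dots,z_{3\nu}$ are pairwise nonproportional polynomials of degree one. By unique factorization, distinct monomials restrict to distinct nonzero polynomials.

Every other symbol is a polynomial in the $z_i$ plus a nonzero linear form in the $u_k$ and $s_0$ belonging to its own equation. For $u_k$ and $v_k$ this form is $u_k$. For the symbols $s_i$ the forms are
\[
s_0+u_1+\dots+u_k\quad(0\leq k\leq r),\qquad s_0+u_{k+1}+\dots+u_r\quad(0<k<r).
\]
These forms distinguish all remaining pairs except $u_k$ and $v_k$, which differ by $\pm m_k\neq0$.
\end{proof}

\bpoint{Two quadrangles}\label{s:quadrangles} Let $\ell$ be the line at infinity of $\A^2$, whose points we name by slopes. Given a point of $Z$, mark on $\ell$ the slope $\infty$ and the values of all the symbols. For each relation, add four affine points $P_1,\dots,P_4$ whose six joins have the following slopes.
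\[
\begin{array}{c|cccccc}
 & P_1P_2 & P_1P_3 & P_2P_3 & P_1P_4 & P_2P_4 & P_3P_4\\ \hline
a+b=c & 0 & b & \infty & \infty & a & c\\
ab=c & 0 & 1 & b & a & c & \infty
\end{array}
\]
The group $\Gamma\cong\A^2\rtimes\Gm$ of translations and dilations fixes $\ell$ pointwise. A unique element of it moves $P_1$ to $(0,0)$ and $P_2$ to $(1,0)$.

In the first row, the slopes other than $c$ then force $P_3=(1,b)$ and $P_4=(0,-a)$. The slope of $P_3P_4$ is $a+b$. In the second row they force $P_3=(\lambda,\lambda)$ and $P_4=(\lambda,a\lambda)$, where $\lambda=b/(b-1)$. The slope of $P_2P_4$ is $ab$.

When the symbols have distinct values, we have $a,b\neq0$ in the first row and $a,b\neq0,1$ in the second. So the four points are distinct and no three are collinear. This includes the case $a=b$ of the second row. Therefore the quadrangle exists exactly when the relation holds, and its position is then given by a free parameter in $\Gamma$.

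\bpoint{The absence of other collinearities}\label{s:generic} Call a line {\em rich} if it contains at least three points of the configuration. Let $\TT_0$ be the type whose rich lines are $\ell$, carrying the marked slopes, and the six joins in each quadrangle, each carrying two vertices and one marked slope.

We claim that over every point of $Z$, general positions of the quadrangles give a configuration of type $\TT_0$. General translates of the quadrangles are disjoint. A triple involving at most one quadrangle is collinear exactly when $\TT_0$ prescribes it, because the marked slopes are distinct and all six slopes of the quadrangle are listed in the table. In any other triple, some quadrangle contributes exactly one point. Translating that quadrangle moves this point off the line through the other two. So each unwanted collinearity is a proper closed condition on the irreducible variety $\Gamma^h$, where $h\geq1$ is the number of relations. This proves the claim.

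As distinguished points we take the slopes $1$ and $\infty$, together with $P_1=(0,0)$ and $P_2=(1,0)$ in the first quadrangle. Fixing them also fixes $\ell$ and the slope $0$. In any realization of $\TT_0$ normalized in this way, the points on $\ell$ give distinct values to the symbols, and these values satisfy the relations by \S\ref{s:quadrangles}. Hence the normalized realizations form an open subset of $Z\times\Gamma^{h-1}$. By the claim, it surjects onto $Z$.

\bpoint{Removing the symmetries}\label{s:rigidify} Let $p_1,\dots,p_M$ be the points of $\TT_0$. Let $i_1,\dots,i_L$ be the sequence consisting of $1,2$ followed by three copies of $1,2,\dots,M$. Consecutive terms are different, $i_1=i_3$, and $i_{L}\neq i_{L-2}$.

Add a general point $q_0\in\A^2$. For $j=1,\dots,L$, add a general point $q_j$ of the line joining $q_{j-1}$ to $p_{i_j}$. By induction this line contains no other earlier point, since the only possible rich line through $q_{j-1}$ at that stage is $\{q_{j-2},q_{j-1},p_{i_{j-1}}\}$. The new rich lines are therefore exactly the triples $\{q_{j-1},q_j,p_{i_j}\}$, whichever realization of $\TT_0$ we started from. Let $\TT$ be the resulting type.

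\tpoint{Proposition}\label{p:encoding}{\em The type $\TT$, read as a type of line arrangements, solves the encoding problem.}

\begin{proof}
(i) Represent each $p_i$ by a vector of the form $(x,y,1)$, $(1,a,0)$ or $(0,1,0)$, and $q_0$ by a vector $(x,y,1)$. Then $q_j$ is represented by $q_{j-1}+\lambda_jp_{i_j}$ for a unique scalar $\lambda_j$. So $R$ is an open subset of $Z\times\Gamma^{h-1}\times\A^{2+L}$ surjecting onto $Z$. As $\Gamma$ is open in $\A^3$, Lemma~\ref{l:distinct} gives (i).

(ii) Each $p_i$ lies on at least three rich lines, and each $q_j$ on at most two. An automorphism therefore permutes the $q_j$. Two of these share a rich line exactly when they are consecutive, so the automorphism fixes or reverses the path $q_0,\dots,q_L$. It cannot reverse the path, because $i_1=i_3$ and $i_L\neq i_{L-2}$. So it fixes each $q_j$. It then fixes $p_{i_j}$, the third point on the line $q_{j-1}q_j$, and every $p_i$ arises in this way.

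(iii) Dually, we must count the lines joining a given point to the others. Each $p_i$ lies on at least three. Each $q_j$ lies off $\ell$, so its joins to the slopes $\infty,0,1,z_1$ are four distinct lines.
\end{proof}

\section{Assembling the pieces}\label{s:assemble}

We begin with two invariants of a germ $g$ in three variables. The first lemma is known \cite{yomdin,luengo,melle}. We include a proof because we need the case of equality.

\tpoint{Lemma}\label{l:mu}{\em If $g_d$ is squarefree, then $\mu(g)\geq(d-1)^3+\mu(C_g)$. Equality holds if and only if $g$ is superisolated.}

\begin{proof}
Choose coordinates $x,y,z$ in which the line $z=0$ is transverse to $C_g$. Then $\partial_xg_d$ and $\partial_yg_d$ have no common zero on this line. By B\'ezout's theorem, $q(u,v)=g_d(u,v,1)$ has $(d-1)^2$ critical points, counted with their Milnor numbers.

The equations $g_x=g_y=0$ define a complete intersection curve, none of whose branches is tangent to $z=0$. The number $\mu(g)$ is the sum of the orders of $g_z$ on these branches, counted with multiplicity. Put $x=uz$ and $y=vz$, and write
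\[
g=z^dG,\qquad G=q(u,v)+z\,g_{d+1}(u,v,1)+\cdots.
\]
The strict transform of the curve is $G_u=G_v=0$. It meets $z=0$ at the critical points $p$ of $q$, with intersection multiplicity the Milnor number of $q$ at $p$. On the strict transform we have
\[
g_z=z^{d-1}(d\cdot G+zG_z).
\]
The factor $z^{d-1}$ contributes $(d-1)^3$ in total. The other factor is a unit unless $q(p)=0$, that is, unless $p$ is a singular point of $C_g$.

Parametrize a branch through such a point so that $z=\tau^a$. Along it, $\frac{dG}{d\tau}=G_z\frac{dz}{d\tau}$. If $G_z$ vanishes identically on the branch, then $\mu(g)=\infty$ and $g_{d+1}(p)=0$, and we are done. Otherwise $G_z=c\tau^b+\cdots$ with $c\neq0$. Then $G=\frac{ac}{a+b}\tau^{a+b}+\cdots$, so $d\cdot G+zG_z$ has order $a+b$. The numbers $a$, counted with multiplicity, sum to $\mu(C_g)$. Finally, $b=0$ exactly when $g_{d+1}(p)\neq0$.
\end{proof}

In particular, $\Omega\subset\Sigma_\mu$.

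\tpoint{Lemma}\label{l:beta}{\em The function $g\mapsto\beta(C_g)$ is locally constant on $\Sigma_\mu$, including at points where $g_d$ is not squarefree.}

\begin{proof}
Blow up the origin. The exceptional plane has multiplicity $d$ in the total transform, and it meets the strict transform along $C_g$. Complete this to an embedded resolution using centers over $C_g$. Every further exceptional divisor has multiplicity greater than $d$. By \ref{s:quoted}(c), the Lefschetz number of $T^d$ is $d\,\beta(C_g)$. Both $d$ and this Lefschetz number are locally constant, by \ref{s:quoted}(a) and (b).
\end{proof}

\bpoint{Openness}\label{s:open} Let $f\in\Sigma_\mu$ be superisolated, with $C=C_f$ {\em any} arrangement of $d$ lines. We show that every $g\in\Sigma_\mu$ near $f$ is superisolated, and that $C_g$ is an arrangement of the same type as $C$.

By \ref{s:quoted}(a), $g$ has multiplicity $d$. So $g_d$ is near $f_d$ and is squarefree, and the singular points of $C_g$ are near those of $C$. Hence $g$ is superisolated, and Lemma~\ref{l:mu} gives $\mu(C_g)=\mu(C)$.

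Let $p$ be a point lying on exactly $m\geq2$ lines of $C$. A local equation of $C_g$ has critical points near $p$ with total Milnor number $(m-1)^2$. Since $\mu(C_g)=\mu(C)$, all of them lie on $C_g$, for every $p$. By \ref{s:quoted}(d) there is just one, say $p'$. By \ref{s:quoted}(a) in two variables, $C_g$ has multiplicity $m$ at $p'$. A plane curve singularity of multiplicity $m$ and Milnor number $(m-1)^2$ is an ordinary $m$-fold point.

The genus formula now shows that the normalizations of $C_g$ and $C$ have the same Euler characteristic, namely $2d$. So $C_g$ has at least $d$ components, and is a union of $d$ lines. Each is near exactly one line of $C$. The $m$ lines through $p'$ can only be those near the $m$ lines through $p$. Thus the types agree, and the openness problem is solved.

\tpoint{Lemma}\label{l:collide}{\em Let $C$ be an arrangement of type $\TT$. Let $C_0$ be the union of the limit lines of a convergent sequence of labeled arrangements of type $\TT$. If two of the limit lines coincide, then $\beta(C_0)<\beta(C)$.}

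\begin{proof}
Adding a new line that meets an arrangement in $k$ points changes $\beta$ by $k-2$. If the arrangement is not a pencil, then $k\geq2$. A triangle has $\beta=0$, so every arrangement other than a pencil has $\beta\geq0$.

By \ref{s:three}(iii), deleting a line from $C$ never leaves a pencil. Deleting and restoring a line with at least four intersection points shows that $\beta(C)\geq2$. A pencil of $c\geq1$ lines has $\beta=2-c\leq1$, so we may assume that $C_0$ is not a pencil.

As $\beta$ depends only on the type, we may take $C$ far along the sequence. For each line of $C_0$, choose one line of $C$ near it, and let $B$ be the union of the chosen lines. Then $B$ is near the reduced curve $C_0$ and has the same degree. So $B$ is not a pencil, and $\beta(C_0)\leq\beta(B)$ by \eqref{e:beta} and semicontinuity. Now add the missing lines of $C$ to $B$ one at a time. There is at least one. No step decreases $\beta$, and by \ref{s:three}(iii) the last step increases it.
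\end{proof}

\bpoint{Closedness}\label{s:closed} Let $g\in\Sigma_\mu$ be the limit of a sequence in $\Omega$. By \ref{s:quoted}(a), $g$ has multiplicity $d$. After passing to a subsequence the labeled lines converge, and $g_d$ is a product of equations of the limit lines.

Let $C$ have type $\TT$. Lemma~\ref{l:beta} gives $\beta(C_g)=\beta(C)$, so the limit lines are distinct by Lemma~\ref{l:collide}. Then $\mu(C_g)=\mu(C)$ by \eqref{e:beta}. Equality therefore holds in Lemma~\ref{l:mu}, and $g$ is superisolated. Applying \S\ref{s:open} at $g$, we see that $C_g$ has the same type as the arrangements far along the sequence. So $g\in\Omega$, and the closedness problem is solved.

\bpoint{Proof of Theorem~\ref{t:global}} For $\rho\in R$, let $Q_\rho$ be the product of the $d$ linear forms given by the vectors in the proof of Proposition~\ref{p:encoding}. Let $W_0$ be the quotient of $\mathrm{GL}_3$ by the scalar $d$th roots of unity. It is a $\Gm$-torsor over $\mathrm{PGL}_3$, so it is smooth, irreducible and rational. Consider the morphism
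\[
R\times W_0\times(\mm^{d+1}/\mm^{\mu+2})\longrightarrow J,\qquad(\rho,A,g')\longmapsto Q_\rho\circ A+g'.
\]
Let $U$ be the Zariski open set of triples whose image is superisolated. It surjects onto $R$, and its image in $J$ is $\Omega$.

The map $U\to\Omega$ is an isomorphism. Indeed, for $g\in\Omega$, the lines of $C_g$ have a unique labeling of type $\TT$, by \ref{s:three}(ii). The four distinguished lines determine the image of $A$ in $\mathrm{PGL}_3$, and hence $\rho$. Then $g$ determines $A\in W_0$ and $g'$. This inverse is holomorphic because the lines depend holomorphically on $g\in\Omega$. To see this, note that multiplication $(\proj^{2\vee})^d\to\proj(\operatorname{Sym}^d\C^3)$ is finite, that its fibers are the orbits of the symmetric group, and that its differential is injective where the factors are distinct. A biholomorphic morphism of varieties is an isomorphism.

By \ref{s:three}(i), $\Omega$ is thus an open subset of $Y'\times W$ surjecting onto $Y'$, where
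\[
W=\A^N\times W_0\times(\mm^{d+1}/\mm^{\mu+2}).
\]
The projection $\pi\colon\Omega\to Y'$ is open and has irreducible fibers, so $\pi^{-1}(Y)$ is connected. By \S\ref{s:open} and \S\ref{s:closed}, it is a connected component of $\Sigma_\mu$. A change of coordinates moves $C_g$ by a projectivity, so it leaves $\rho$ and $\pi(g)$ unchanged. \qed

\bpoint{From jets to unfoldings}\label{s:slice} We recall the standard comparison between $S(f)$ and $\Sigma_\mu$, for any $n$. Write $j$ for the $(\mu+1)$-jet at the origin. The group $\mathcal{G}$ of jets of coordinate changes acts on $J$ and preserves $\Sigma_\mu$. The tangent space to the orbit of $jf$ is $\mm\Jac(f)/\mm^{\mu+2}$. Define
\[
\Psi\colon(\C^n\times\C^\mu,0)\to\OO/\mm^{\mu+2},\qquad\Psi(x,t)=j\bigl(F_t(x+\,\cdot\,)\bigr).
\]
Its partial derivatives at $0$ are the $\partial_if$ and the $\varphi_i$. These form a basis of $\OO/\mm\Jac(f)$, since the $\partial_if$ are a regular sequence. So $\Psi^{-1}(J)$ is smooth, and $\Psi$ embeds it in $J$ as a slice complementary to the orbit. Choose a smooth germ $H\subset(\mathcal{G},1)$ that maps isomorphically onto the germ of the orbit. The action then gives an isomorphism $H\times\Psi^{-1}(\Sigma_\mu)\cong(\Sigma_\mu,jf)$.

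The critical locus of $F$ is finite and flat of degree $\mu$ over $(\C^\mu,0)$. So the barycenter $x(t)$ of the critical points of $F_t$, weighted by their Milnor numbers, is holomorphic in $t$: its coordinates are traces divided by $\mu$. For $t\in S(f)$ it is the unique critical point. Hence $t\mapsto(x(t),t)$ is inverse to the projection $\Psi^{-1}(\Sigma_\mu)\to S(f)$, and we obtain
\begin{equation}\label{e:slice}
(\Sigma_\mu,jf)\cong H\times S(f).
\end{equation}

\bpoint{Proof of Theorem~\ref{t:local}} The converse assertion is \eqref{e:slice}, since $\Sigma_\mu$ is defined over $\Q$.

For the first assertion, we may assume that $Y$ is affine and connected. Take the class given by Theorem~\ref{t:global}, and a point $f$ of it over $y$. The projection $\pi\colon(\Sigma_\mu,f)\to(Y,y)$ is flat with smooth fiber. Being $\mathcal{G}$-invariant, it factors through the second projection in \eqref{e:slice}. The induced map $S(f)\to(Y,y)$ is then also flat with smooth fiber, so $S(f)\cong(Y,y)\times(\C^k,0)$ for some $k$.

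This settles $n=3$. For $n>3$, add $x_4^2+\dots+x_n^2$ to $f$ and to its unfolding, which does not change $S(f)$. \qed

\end{document}
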